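\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\tQ}{\tilde Q}
\newcommand{\trho}{\tilde\rho}

\begin{document}
\title[Squeezing functions of domains of finite type]{On squeezing functions of pseudoconvex domains of finite type and Levi corank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deng, Guan and Zhang proved that a smoothly bounded planar domain is holomorphic homogeneous regular, meaning that its squeezing function is bounded away from zero. We prove the same for every smoothly bounded pseudoconvex domain of finite type in $\CC^2$, and in $\CC^n$ when the Levi form has at most one zero eigenvalue at each boundary point. No convexity or convexifiability is assumed. The lower limit of the squeezing function at a boundary point is bounded below in terms of the dimension and the type alone. By a theorem of Forn{\ae}ss and Rong, two zero eigenvalues cannot be allowed. We also show that the associated polynomial models are biholomorphic to bounded holomorphic homogeneous regular domains. In particular, every Kohn--Nirenberg domain is biholomorphic to a bounded domain.
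\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

One way to measure the geometry of a bounded domain at a point is to ask how large a ball around that point can be covered when the whole domain is embedded in the unit ball. Following work of Liu, Sun and Yau \cite{LSY} and of Yeung \cite{Yeung}, Deng, Guan and Zhang \cite{DGZ1} turned this question into a biholomorphic invariant.

\begin{defn}
Write $B_r$ for the open ball of radius $r$ about $0\in\CC^n$. The \emph{squeezing function} $s_D$ of a bounded domain $D\subset\CC^n$ assigns to $p\in D$ the supremum of those $r$ for which some injective holomorphic map $f:D\to B_1$ satisfies $f(p)=0$ and $B_r\subset f(D)$. The domain is \emph{holomorphic homogeneous regular} if $\inf_Ds_D>0$.
\end{defn}

On a holomorphic homogeneous regular domain the Carath\'eodory, Kobayashi, Bergman and K\"ahler--Einstein metrics are complete and mutually equivalent \cite{LSY,Yeung}. So one wants to recognize such domains from their boundaries.

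The principal boundary theorem of \cite{DGZ1} says that $s_D\to1$ at the boundary of a smoothly bounded planar domain, which is therefore holomorphic homogeneous regular. It was extended to strongly pseudoconvex domains in \cite{DGZ2}, with the help of the exposing theorem of Diederich, Forn{\ae}ss and Wold \cite{DFW}. At a weakly pseudoconvex point of the kind studied below, $s_D$ does not tend to $1$ \cite{JK,Nikolov} (see also \cite{Qin}). There the question is whether a positive lower bound survives.

Such a bound is known for convex domains \cite{Frankel,KZ}, for $\CC$-convex domains \cite{NA}, and for domains satisfying a convexifiability condition at their weakly pseudoconvex points \cite{Bharali}. A localized squeezing function has been studied along special tangential sequences in \cite{Ninh}. However, a finite type point in $\CC^2$ need not be convexifiable, nor even have a local holomorphic support function \cite{KN}. Forn{\ae}ss and Rong \cite{FR} asked whether finite type always gives a lower bound, and found counterexamples in $\CC^3$, at points where the Levi form has two zero eigenvalues. To our knowledge the question has remained open in $\CC^2$.

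We answer it affirmatively in $\CC^2$, and in every dimension when there is at most one zero eigenvalue. Let $D\subset\CC^n$, $n\ge2$, be a bounded pseudoconvex domain with $C^\infty$ boundary of finite D'Angelo type. We prove that if $p\in\partial D$ has type $k$ and the Levi form at $p$ has rank at least $n-2$, then
\begin{equation}\label{eq:main}
\liminf_{D\ni x\to p}s_D(x)\ge c(n,k)>0 .
\end{equation}
The approach to $p$ is unrestricted, and the constant does not depend on $D$ (Theorem \ref{thm:main}). For $n=2$ the rank condition is empty. Thus \emph{every smoothly bounded pseudoconvex domain of finite type in $\CC^2$ is holomorphic homogeneous regular} (Corollary \ref{cor:hhr}).

The method also applies to the unbounded models $\{\re w+\|\zeta\|^2+P(z)<0\}$, where $P$ is a subharmonic, nonharmonic polynomial on $\CC$. They are biholomorphic to bounded domains, and their squeezing functions have a lower bound depending only on the dimension and the degree (Theorem \ref{thm:models}). This settles the question, recorded as open by Ahn, Gaussier and Kim \cite{AGK}, whether every Kohn--Nirenberg domain has a bounded realization.

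Scaling alone does not prove \eqref{eq:main}. It describes a small part of $D$, whereas $s_D$ requires an embedding of all of $D$. We construct embeddings which magnify a neighborhood of a boundary point and collapse the rest of the domain towards a single point. The images accumulate on a polynomially convex set, on which the base points converge to an interior point or to a boundary point of smaller type. The construction can then be repeated.

Several ingredients come from earlier work. The bumping of a homogeneous model and its Riemann surface of sectors go back to Bedford and Forn{\ae}ss \cite{BF} (see also \cite{FS}); our function $e^{kL}$ below is a version of their homogeneous function. The idea of drawing a boundary point out along an arc is that of \cite{DFW}. The normal forms and the scaling follow \cite{Catlin2,Cho,Berteloot}. The new steps are a map that makes a nonconvexifiable point thin enough to be drawn out, the polynomial convexity of the limit, and the induction on the type.

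The paper is arranged as follows. In \S\ref{sec:chart} we construct coordinates on a conic neighborhood of a homogeneous model. In \S\ref{sec:infinity} we send a boundary point to infinity by a global embedding. In \S\ref{sec:hull} we prove that compactified models are polynomially convex. In \S\ref{sec:bound} we prove \eqref{eq:main}, and in \S\ref{sec:special} we treat the models and some examples.

\section{Coordinates on homogeneous models}\label{sec:chart}

In this section we show that a neighborhood of a homogeneous model can be parametrized by a part of the product of a bounded set and a strip.

Points of $\CC^n$ are written $x=(z,\zeta,w)\in\CC\times\CC^{n-2}\times\CC$, and $\e=(0,0,1)$. When $n=2$, everything involving $\zeta$ is to be omitted. The letters $c,C$ denote positive constants that may change from line to line. For a real function $P$ on $\CC$ put
\[
\rho_P=\re w+\|\zeta\|^2+P(z),\qquad \Omega_P=\{\rho_P<0\}.
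\]
Until the end of \S\ref{sec:hull} we fix a real homogeneous polynomial $Q$ of degree $k$ on $\CC$ which is subharmonic and not harmonic. Then $k\ge2$ is even. Put
\[
\lambda\star x=(\lambda z,\lambda^{k/2}\zeta,\lambda^kw),\qquad
[x]=(|z|^k+\|\zeta\|^2+|w|)^{1/k}.
\]
Thus $[\lambda\star x]=|\lambda|[x]$, and $\|x\|\le C[x]$ on bounded sets. We begin with the standard bumping lemma.

\begin{lem}\label{lem:bump}
There are $\beta>0$ and a $C^2$ function $\tQ(z)=|z|^k\tilde q(\arg z)$, with $\tilde q$ smooth, such that $\tQ\le Q-3\beta|z|^k$ and $\Delta\tQ\ge\beta|z|^{k-2}$.
\end{lem}
\begin{proof}
Write $Q=|z|^kq(\arg z)$, so that $\Delta Q=|z|^{k-2}(q''+k^2q)$. The trigonometric polynomial $q''+k^2q\ge0$ has finitely many zeros on the circle. Choose a smooth periodic $h>0$ with $h''+k^2h<0$ at these zeros. Take $h=1$ if there are none, as is the case for $k=2$. Then $\tilde q=q-\epsilon h$ works for small $\epsilon>0$.
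\end{proof}

Put $\trho=\re w+\tQ(z)$. We use variables $t=(\tau,t')\in\CC\times\CC^{n-2}$ and $L\in\CC$.

\begin{thm}\label{thm:chart}
There are $\kappa,M>0$, holomorphic functions $Z,W$ and continuous real functions $a,b$ on $\{|\tau|<1+4\kappa\}$ with the following properties. Set
\begin{gather*}
\Pi(t,L)=e^L\star(Z(\tau),t',W(\tau)),\\
E_j=\{|\tau|\le1+j\kappa,\ \|t'\|\le M+j\kappa,\ a(\tau)-j\kappa\le\im L\le b(\tau)+j\kappa\},
\end{gather*}
and $\Sigma_j=\Pi(E_j)$, for $j=0,1,2,3$. Then:
\begin{enumerate}
\item $a$ and $-b$ are subharmonic, $a<0<b$, and $|\im L|\le\alpha_0$ on $E_3$ for some $\alpha_0<\pi/2$;
\item $Z(0)=0$, $Z'(0)\ne0$, and $W(0)=-\omega$ with $|\omega|=1$, $\re\omega>0$;
\item $\Pi$ is injective near $E_3$, and $0,\e\notin\Sigma_3$;
\item $\{x\neq0:\trho+\beta|z|^k+\|\zeta\|^2\le0\}\subset\Sigma_0\subset\{\trho\le0\}$.
\end{enumerate}
\end{thm}

\begin{proof}
We first take $n=2$. For $x=(z,w)\ne0$ let $f_x(\theta)=\trho(e^{i\theta}\star x)$, $\theta\in\mathbb R$. The function $f=f_x$ satisfies $f''+k^2f>0$ if $z\ne0$, and equals $\re(e^{ik\theta}w)$ if $z=0$. Hence
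\[
k\bigl(f(\theta_0)+f(\theta_0+\pi/k)\bigr)=\int_{\theta_0}^{\theta_0+\pi/k}(f''+k^2f)\sin k(\theta-\theta_0)\,d\theta\ge0,
\]
so every component of $\{f<0\}$ has length at most $\pi/k$. Moreover $f''>0$ at any critical point where $f\le0$. So each component contains exactly one critical point, and $f'\ne0$ at its endpoints. In particular different components have disjoint closures.

Consider the surface
\[
S=\{x:f_x(0)=-1,\ f_x'(0)=0\}
=\Bigl\{\Bigl(z,\,-1-\tQ(z)+\frac ik|z|^k\tilde q'(\arg z)\Bigr):z\in\CC\Bigr\},
\]
and the map $\Psi:S\times\CC\to\CC^2$, $\Psi(y,\ell)=e^\ell\star y$. At a point of $S$ the derivatives of $(f_x(0),f_x'(0))$ in the directions $\re\ell$ and $\im\ell$ are $(-k,0)$ and $(0,f_x''(0))$. So $\Psi$ is a local diffeomorphism. Let $(a_0(y),b_0(y))$ be the component of $\{f_y<0\}$ containing $0$. Its endpoints are continuous in $y$, since they are simple zeros.

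If $x=e^\ell\star y$, then $f_x(\theta)=e^{k\re\ell}f_y(\theta+\im\ell)$. It follows that $\Psi$ maps $\{a_0\le\im\ell\le b_0\}$ bijectively onto the set of $x$ for which $0$ lies in the closure of a component of $\{f_x<0\}$. Indeed, $-\im\ell$ must be the critical point of that component, and $-e^{k\re\ell}$ the minimum of $f_x$ on it. This set contains
\[
\mathcal A=\{x\ne0:\trho+\beta|z|^k\le0\}.
\]
For $x\in\mathcal A$ we have $-e^{k\re\ell}\le\trho(x)\le-\beta e^{k\re\ell}|z(y)|^k$. Thus $\mathcal A$ lies over the compact set $S_0=\{y\in S:|z(y)|^k\le1/\beta\}$.

Give $S\times\CC$ the complex structure pulled back by $\Psi$. Translation in $\ell$ is a free, proper, holomorphic action of $\CC$. So $S$ is a Riemann surface and $S\times\CC\to S$ is a holomorphic principal $\CC$-bundle. Since $S$ is homeomorphic to the plane, it is biholomorphic to $\{|\tau|<R\}$ for some $R\le\infty$. We arrange that $\tau=0$ corresponds to $(0,-1)$, that $R>1$, and that $S_0\subset\{|\tau|<1\}$. The bundle has a holomorphic section because $H^1(S,\mathcal O)=0$. In the resulting trivialization $\Psi$ becomes a locally biholomorphic map $\Pi(\tau,L)=e^L\star(Z(\tau),W(\tau))$ omitting $0$. The set $\{a_0\le\im\ell\le b_0\}$ becomes $\{a(\tau)\le\im L\le b(\tau)\}$, where $0<b-a\le\pi/k$.

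By the implicit function theorem $a$ and $b$ are $C^2$. Along each of its two boundary hypersurfaces, this set has the plurisubharmonic local defining function $\trho\circ\Pi$. The Levi condition gives $\Delta a\ge0\ge\Delta b$. Fix $R_1\in(1,R)$, and let $v$ be the harmonic function on $\{|\tau|<R_1\}$ with boundary values $(a+b)/2$. The maximum principle gives $a<v<b$. Replace $(Z,W)$ by $e^{\lambda}\star(Z,W)$, where $\lambda$ is holomorphic and $\im\lambda=v$. This replaces $a,b$ by $a-v,b-v$, so that now $a<0<b$. The free real constant in $\lambda$ lets us take $|W(0)|=1$. We have $Z(0)=0$, and $\re W(0)=\trho(\Pi(0,0))<0$. The Jacobian of $\Pi$ is $e^{(k+1)L}(kZ'W-ZW')$, so $Z'(0)\ne0$. This proves (2) and (4), and also (1) for small $\kappa$.

The map $\Pi$ is locally injective, is injective on $E_0$, and turns real translations in $L$ into dilations. The set $E_0$ is compact modulo these translations, and $[\Pi]$ is comparable to $e^{\re L}$. Hence $\Pi$ is injective on a uniform neighborhood of $E_0$. Otherwise we could translate pairs of distinct points with equal images and pass to a limit in $E_0$, contradicting one of the two injectivity properties. The same compactness shows that $\e\notin\Sigma_3$ for small $\kappa$, since $\trho(\e)=1$. This proves (3).

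For $n>2$ use the same $Z,W,a,b$. Then $(z,w)$ determines $(\tau,L)$, after which $\zeta$ determines $t'$. At a point of the first set in (4) we have $(z,w)\in\mathcal A$, and $\|t'\|^2\le-e^{-k\re L}\trho$. The right side is bounded by a constant, which we call $M^2$.
\end{proof}

From now on we regard $t$ and $L$ as holomorphic functions on $\Sigma_3$. There $e^{\re L}$ is comparable to $[x]$. The sets $\Sigma_j$ are closed in $\CC^n\setminus\{0\}$, are invariant under $x\mapsto r\star x$ for $r>0$, and satisfy $\Sigma_j\subset\Int\Sigma_{j+1}$. By compactness of $\Sigma_j\cap\{[x]=1\}$, the Euclidean balls $B(x,\cdot)$ satisfy
\begin{equation}\label{eq:margin}
B(x,c[x]^k)\subset\Int\Sigma_{j+1}\qquad\text{for $x$ in a bounded part of $\Sigma_j$},\ j\le2.
\end{equation}
We define an injective holomorphic map on $\Sigma_3$ by
\begin{equation}\label{eq:Phi}
\Phi=(e^{-L}t,\ e^{-L}).
\end{equation}
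It satisfies $\Phi(r\star x)=\Phi(x)/r$ and $\|\Phi(x)\|\le C/[x]$. It will play the role of the Cayley transform.

\section{Sending a boundary point to infinity}\label{sec:infinity}

A \emph{Stein compact} is a compact set with a basis of pseudoconvex open neighborhoods. The goal of this section is the following global version of $\Phi$.

\begin{thm}\label{thm:infinity}
Let $K\subset\CC^n$ be a Stein compact containing $0$, such that $K\setminus\{0\}$ is contained in $\Int\Sigma_1$ near $0$. Then there are an open set $U\subset\CC^n\setminus\{0\}$, containing $K\setminus\{0\}$ and $B_r\cap\Int\Sigma_1$ for some $r>0$, and an injective holomorphic map $G:U\to\CC^n$ such that
\[
\|G(x)\|\le C/[x]\ \text{ on }U,\qquad [x]\,\|G(x)-\Phi(x)\|\to0\ \text{ as }\Int\Sigma_1\ni x\to0 .
\]
\end{thm}

The proof uses four lemmas. The first provides a path to infinity.

\begin{lem}\label{lem:curve}
There are $\alpha\in(0,\pi/8)$, $c_0>0$, $r_0\in(0,1/3)$ and a holomorphic map $\gamma:\CC\setminus\{-1\}\to\CC^n$ such that, with $\Lambda=\{|\arg\xi|\le\alpha\}\cup\{0\}$:
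\begin{enumerate}
\item $\gamma(\xi)-\xi\e$ is $O(\xi^2)$ at $0$ and $O(\xi^{-2})$ at $\infty$;
\item the map $\Theta(y,\xi)=(y,0)+\gamma(\xi)$, $y\in\CC^{n-1}$, satisfies
\[
\|\Theta(y,\xi)-\Theta(y',\xi')\|\ge c_0(\|y-y'\|+|\xi-\xi'|)
\]
for $\|y\|,\|y'\|\le c_0$ and $\xi,\xi'\in\Lambda$;
\item $\gamma(\Lambda\setminus\{0\})$ misses $K\cup(\Sigma_3\cap B_{3r_0})$, and $K\cap\overline B_{3r_0}\subset\Int\Sigma_1\cup\{0\}$.
\end{enumerate}
\end{lem}
\begin{proof}
The complement of $K$ is connected. Indeed, suppose it has a bounded component $O$. Take a pseudoconvex open set $V\supset K$ omitting a point of $O$, and a point $q$ of largest norm in the compact set $O\setminus V$. Near $q$, the set $V$ contains the exterior of a sphere through $q$. The continuity principle gives $q\in V$, a contradiction.

Since $\e\notin\Sigma_3$, the point $\xi\e$ is outside $K$ for small $\xi>0$. So there is a smooth curve $\gamma_0:[0,\infty)\to\CC^n$ which misses $K$ for $\xi>0$ and equals $\xi\e$ for small and for large $\xi$. By general position we may assume that it is embedded and that its last component has nowhere vanishing derivative. Write
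\[
\gamma_0(\xi)=\xi\e+\xi^2(1+\xi)^{-4}p_0\bigl(1/(1+\xi)\bigr),
\]
with $p_0$ smooth on $[0,1]$. Define $\gamma$ by replacing $p_0$ with a polynomial map close to it in $C^1[0,1]$. Then (1) holds. If the approximation is close enough, $\gamma$ is injective on $[0,\infty)$, its last component has nonvanishing derivative there, and $\gamma(\xi)\notin K$ for $\xi>0$. For small $\xi$ the last assertion holds because $\xi^{-1/k}\star\gamma(\xi)\to\e$, uniformly over the approximants. Fix such a $\gamma$.

As $\xi\to0$ in $\CC$ we have $|\xi|^{-1/k}\star\gamma(\xi)-(\xi/|\xi|)\e\to0$. So for small $\alpha$ and small nonzero $\xi\in\Lambda$, the point $\gamma(\xi)$ is outside $\Sigma_3\cup\{0\}$. Since $\gamma(\xi)\to\infty$ at infinity, compactness gives (3) for small $\alpha$ and $r_0$.

Suppose that (2) fails for a sequence of values $\alpha,c_0\to0$. Since $\Theta-\mathrm{id}$ is bounded for $\re\xi\ge0$, the differences $\xi-\xi'$ of the offending pairs are bounded. The pairs cannot tend to infinity, where the derivative of $\Theta-\mathrm{id}$ tends to $0$. So along a subsequence $\xi$ and $\xi'$ converge in $[0,\infty)$. The limits agree because $\gamma$ is injective there. But $\Theta$ is biholomorphic near each point of $\{0\}\times[0,\infty)$, a contradiction.
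\end{proof}

For a small compact neighborhood $K'$ of $K$ put
\[
X=X(K')=\{x\in K':x\in\Sigma_1\text{ or }\|x\|\ge r_0\}.
\]
We always take $K'$ so small that $K'\cap\{r_0\le\|x\|\le3r_0\}\subset\Int\Sigma_1$. The set $X\cup\{0\}$ is compact. The interior of $X$ contains $K\setminus\{0\}$, and contains $B_r\cap\Int\Sigma_1$ for small $r$. Set
\[
N_0=2n(k+1),\qquad N=N_0+k.
\]

\begin{lem}\label{lem:cousin}
Let $0<r\le r_0$, and let $\chi\in C_c^\infty(B_{2r})$ equal $1$ near $\overline B_r$. For all small $K'$ there are a neighborhood $O$ of $X(K')$ and a constant $C$ with the following property. If $f$ is holomorphic on $B_{2r}\cap\Int\Sigma_2$ and $|f|\le m$ where $\|x\|>r$, then there is a smooth function $v$ on $\CC^n$, holomorphic near $0$, such that $\chi f+v$ is defined and holomorphic on $O$, and
\[
|v(x)|\le Cm\|x\|^{N+1},\qquad\|dv(x)\|\le Cm\|x\|^N .
\]
\end{lem}
\begin{proof}
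Choose a bounded pseudoconvex open set $V\supset K$ with $V\cap\{r\le\|x\|\le3r_0\}\subset\Int\Sigma_1$, and an open set $V'$ with $K\subset V'\Subset V$. The form $f\bar\partial\chi$, extended by zero, is smooth and $\bar\partial$-closed on $V$. H\"ormander's $L^2$ theorem \cite[\S4.4]{Hormander} gives a solution of $\bar\partial v=-f\bar\partial\chi$ with $L^2$ norm at most $Cm$. By the Cauchy estimates for $f$ and interior regularity, its $C^{N+1}$ norm on any given compact subset of $V$ is at most $Cm$. It is holomorphic near $0$. Subtract its Taylor polynomial of degree $N$ at $0$, and multiply by a fixed function in $C_c^\infty(V)$ equal to $1$ on $V'$. The lemma follows with $K'\subset V'$ and $O=V'\cap(\Int\Sigma_2\cup\{\|x\|>r\})$.
\end{proof}

\begin{lem}\label{lem:lip}
Let $0<r\le r_0$, and let $Y:B_{2r}\cap\Int\Sigma_2\to\CC^n$ be holomorphic. Let $x,x'\in\Sigma_1\cap\overline B_r$ with $\|x'\|\le\|x\|$.
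\begin{enumerate}
\item If $\|Y(y)\|\le A\|y\|^{N+1}$ for all $y$, then $\|Y(x)-Y(x')\|\le C\|x\|^{N_0+1}\|x-x'\|$.
\item If $Y$ is injective, $\|Y\|\le A$ and $|\det Y'(y)|\ge\|y\|^n/A$ for all $y$, then $\|Y(x)-Y(x')\|\ge c\|x\|^{N_0}\|x-x'\|$.
\end{enumerate}
The constants depend on $Y$ only through $A$.
\end{lem}
\begin{proof}
By \eqref{eq:margin}, $Y$ is holomorphic on $B(x,d)$, where $d=c\|x\|^k\le\|x\|/2$. For (1), use the Cauchy estimates if $\|x-x'\|\le d/2$, and the bound on $\|Y(x)\|+\|Y(x')\|$ otherwise.

For (2), we have $\|Y'\|\le C/d$ and $\|Y''\|\le C/d^2$ on $B(x,d/2)$. So the least singular value of $Y'(x)$ is at least $m=cd^{n-1}\|x\|^n$. Also $\|Y'-Y'(x)\|\le m/2$ on $B(x,d_1)$, where $d_1=cmd^2$. If $x'\in B(x,d_1)$, it follows that $\|Y(x)-Y(x')\|\ge m\|x-x'\|/2$. By the contraction principle, $Y(B(x,d_1))$ contains $B(Y(x),md_1/2)$. So if $x'\notin B(x,d_1)$, injectivity gives $\|Y(x)-Y(x')\|\ge md_1/2\ge c\|x\|^{N_0}$.
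\end{proof}

The last lemma makes $X$ thin at the origin. Put
\[
\varepsilon=\min(\alpha/\pi,\kappa),\qquad u=e^{-\varepsilon L}.
\]
On $\Sigma_3$ we have $|\arg u|\le\varepsilon\alpha_0<\alpha/2$, and $|u|$ is comparable to $[x]^{-\varepsilon}$. All powers and logarithms below are principal.

\begin{lem}\label{lem:thin}
For a suitable $K'$ there is a map $F$ into $\CC^n$, holomorphic near $X$ and on $\Int\Sigma_2$ near $0$, such that:
\begin{enumerate}
\item $\|F(x)-F(x')\|\ge c\|x\|^{N_0}\|x-x'\|$ for $x,x'\in X$ with $\|x'\|\le\|x\|$;
\item $F(X)\cap\gamma(\Lambda)=\emptyset$;
\item for some $c_1\in\CC\setminus\{0\}$ and $c_2,c_3>0$, as $x\to0$ in $\Int\Sigma_2$,
\[
F=\bigl(c_1(\tau+o(1))u^{-1-1/k},\ c_2(t'+o(1))u^{-3/2},\ -c_3\omega(1+o(1))u^{-1}\bigr).
\]
\end{enumerate}
\end{lem}
\begin{proof}
For $s,\mu\in(0,1]$ define $T_s(t,L)=(\sigma(L)t,\varphi(L))$ on $\{|\im L|<\pi/2\}$, where
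\[
\sigma=\frac1{1+\mu su},\qquad\varphi=L+\Bigl(\frac1\varepsilon-\frac1k\Bigr)\log(1+su).
\]
The derivative $\varphi'=(1+\varepsilon su/k)/(1+su)$ has positive real part on this convex strip. So $\varphi$, and hence $T_s$, is injective. We also have $|\sigma|\le1$, $|\varphi'|\ge c$ and $\re\varphi\ge\re L$.

We claim that $T_s(E_j)\subset E_{j+1}$ for $j=1,2$ and all $s$, if $\mu$ is small. Since $\arg(1+su)$ lies between $0$ and $-\varepsilon\im L$, the number $\im\varphi$ lies between $0$ and $\im L$. As $|su|\to\infty$, we have $\im\varphi-(\varepsilon/k)\im L\to0$. So there is $u_0$ such that $|\im\varphi|\le\kappa$ when $|su|\ge u_0$. At such points the claim follows from $a<0<b$ and $|\sigma|\le1$. When $|su|\le u_0$, we have $(t,\varphi)\in E_j$ and $|\sigma-1|\le\mu u_0$. Then the claim follows from the uniform continuity of $a$ and $b$ on $\{|\tau|\le1+3\kappa\}$. Fix such a $\mu$.

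Thus $Y_s=\Pi\circ T_s\circ\Pi^{-1}$ is injective on $\Sigma_2$ and maps $\Sigma_1$ into $\Sigma_2$. On $\Sigma_2\cap B_{2r_0}$ we have, uniformly in $s$,
\begin{equation}\label{eq:Ys}
c[x]\le[Y_s(x)]\le C[x]^{\varepsilon/k},\qquad|\det Y_s'(x)|\ge c\|x\|^n .
\end{equation}
The first estimate holds because $[Y_s]$ is comparable to $e^{\re\varphi}$. For the second, the Jacobian of $\Pi$ has the form $e^{dL}J(\tau)$ with $d>0$ and $J$ nonvanishing. Therefore
\[
\det Y_s'=e^{d(\varphi-L)}\sigma^{n-1}\varphi'\,J(\sigma\tau)/J(\tau),
\]
and $|\sigma|\ge(1+|u|)^{-1}\ge c\|x\|$. As $s\to0$, $Y_s\to\mathrm{id}$ uniformly on $\Sigma_2\cap B_{2r_0}$. This is clear away from $0$, and near $0$ we use \eqref{eq:Ys}.

Apply Lemma \ref{lem:cousin}, with $r=r_0$, to the components of $Y_s-\mathrm{id}$. Take $K'$ so small that $K'\setminus B_{r_0}$ misses the closed set $\gamma(\Lambda)$. We obtain holomorphic maps
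\[
F_s=\mathrm{id}+\chi(Y_s-\mathrm{id})+v_s,
\]
with $v_s(0)=0$, $\|dv_s(x)\|\le m_s\|x\|^N$ and $m_s\to0$. They converge uniformly to the identity on a fixed neighborhood of $X$. We show that $F=F_s$ works for small $s$.

If $\|x\|\le r_0$, then (1) follows from $F=Y_s+v_s$ and Lemma \ref{lem:lip}(2), whose constant is independent of $s$. If $\|x'\|\ge r_0/2$, it holds because the Lipschitz constant of $F_s-\mathrm{id}$ on the compact set $X\setminus B_{r_0/2}$ tends to $0$. In the remaining case $\|x-x'\|\ge r_0/2$, and uniform convergence suffices.

Uniform convergence also gives (2) on $X\setminus B_{r_0}$. If $x\in X\cap B_{r_0}$, then $B(Y_s(x),c\|x\|^k)\subset\Sigma_3$ by \eqref{eq:margin} and \eqref{eq:Ys}. So $F(x)\in\Sigma_3\cap B_{3r_0}$ for small $s$, and this set misses $\gamma(\Lambda)$.

Finally fix $s$ and let $x\to0$. Then $\sigma=(\mu su)^{-1}(1+o(1))$ and $e^\varphi=s^{1/\varepsilon-1/k}u^{-1/k}(1+o(1))$. Substitute these in
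\[
Y_s=\bigl(e^\varphi Z(\sigma\tau),\ e^{k\varphi/2}\sigma t',\ e^{k\varphi}W(\sigma\tau)\bigr).
\]
Theorem \ref{thm:chart}(2) and $v_s=O(|u|^{-2})$ now give (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinity}]
Let $F_n$ be the last component of $F$. The function $f=-\omega/F_n=(1+o(1))u/c_3$ is holomorphic on $\Int\Sigma_2$ near $0$. Apply Lemma \ref{lem:cousin} with a small $r$, and shrink $K'$. We get a function $g$, holomorphic near $X$, with $g=f+O(\|x\|^{N+1})$ on $\Int\Sigma_2$ near $0$. Near $0$ both $f$ and $g$ take values in $\Lambda$, and on the rest of $X$ the function $g$ is bounded. So
\[
G_\eta=F+\gamma(\eta g)
\]
is holomorphic near $X$ for small $\eta\in(0,1]$. We show that it is injective on $X$ for small $\eta$.

First consider $H_\eta(y,w)=(y,w)+\gamma(-\eta\omega/w)$ on the set where $\|(y,w)\|\le r_1$, $w\ne0$ and $-\omega/w\in\Lambda$. We claim that for small $r_1\le c_0$,
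\begin{equation}\label{eq:H}
\|H_\eta(y,w)-H_\eta(y',w')\|\ge c(\|y-y'\|+|w-w'|),
\end{equation}
with $r_1$ and $c$ independent of $\eta$. Put $\xi=-\eta\omega/w$ and $\xi'=-\eta\omega/w'$. Then $H_\eta(y,w)=\Theta(y,\xi)+w\e$, and
\[
w-w'=\lambda(\xi-\xi'),\qquad\lambda=\frac{\eta\omega}{\xi\xi'},\qquad|\arg\lambda|\le\frac\pi2+2\alpha\le\frac{3\pi}4 .
\]
If $|\lambda|\le c_0/2$, then \eqref{eq:H} follows from Lemma \ref{lem:curve}(2). Otherwise $|\xi\xi'|<2\eta/c_0$. Since $|\xi|,|\xi'|\ge\eta/r_1$, both are then less than $2r_1/c_0$. By Lemma \ref{lem:curve}(1), the difference in \eqref{eq:H} is
\[
\bigl(y-y',\,(1+\lambda)(\xi-\xi')\bigr)+O(r_1|\xi-\xi'|).
\]
The bound on $\arg\lambda$ gives $|1+\lambda|\ge c(1+|\lambda|)$, and \eqref{eq:H} follows for small $r_1$.

Near $0$ we have
\[
G_\eta=H_\eta\circ F+\bigl(\gamma(\eta g)-\gamma(\eta f)\bigr).
\]
Since $\gamma'$ is bounded on the convex set $\Lambda$, the last term is $O(\|x\|^{N+1})$, uniformly in $\eta$. By \eqref{eq:H}, Lemma \ref{lem:thin}(1) and Lemma \ref{lem:lip}(1),
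\[
\|G_\eta(x)-G_\eta(x')\|\ge(c-C\|x\|)\|x\|^{N_0}\|x-x'\|
\]
for $x,x'\in X$ near $0$ with $\|x'\|\le\|x\|$. Thus $G_\eta$ is injective on $X\cap B_{r_2}$, for some $r_2$ independent of $\eta$.

By Lemma \ref{lem:thin}(2), the compact set $F(X\setminus B_{r_2})$ has distance $2d>0$ from $\gamma(\Lambda)$. Choose $r_3<r_2$ such that $\|F\|<d$ and $g\in\Lambda$ on $X\cap B_{r_3}$. On $X\setminus B_{r_3}$, the supremum and the Lipschitz constant of $\gamma(\eta g)$ are $O(\eta)$. So by Lemma \ref{lem:thin}(1) we can fix $\eta$ such that $G_\eta$ is injective there and $\|G_\eta-F\|<d$ there. Now the distance from $G_\eta(x)$ to $\gamma(\Lambda)$ is less than $d$ on $X\cap B_{r_3}$, and greater than $d$ on $X\setminus B_{r_2}$. Hence $G_\eta$ is injective on $X$.

It remains to correct the exponents. Write $G_\eta=(G^z,G^\zeta,G^w)$. As $x\to0$, we have $\gamma(\eta g)=\eta g\e+O(|u|^{-2})$. So $G^z$ and $G^\zeta$ have the asymptotics in Lemma \ref{lem:thin}(3), and $G^w=(\eta/c_3)(1+o(1))u$. Put $h=(c_3/\eta)G^w+A$ with a large constant $A>0$. Since $|\arg u|\le\varepsilon\alpha_0$ and $G^w$ is bounded away from the origin, we have $h\neq0$ and $|\arg h|<\varepsilon\pi/2$ on all of $X$. The power $h^{1/\varepsilon}$ is injective on this sector. Therefore
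\[
G=\bigl(c_1^{-1}h^{1+1/k+1/\varepsilon}G^z,\ c_2^{-1}h^{3/2+1/\varepsilon}G^\zeta,\ h^{1/\varepsilon}\bigr)
\]
is injective on $U=\Int X$. It is bounded outside each neighborhood of $0$. Since $h=(1+o(1))u$ and $u^{1/\varepsilon}=e^{-L}$, it equals $e^{-L}((t,1)+o(1))$ as $x\to0$.
\end{proof}

\section{Polynomial convexity of compactified models}\label{sec:hull}

To apply Theorem \ref{thm:infinity} repeatedly, we need the limit sets that it produces to be Stein compacts. Polynomially convex compact sets are Stein compacts, so the following theorem is enough.

\begin{thm}\label{thm:hull}
Let $P$ be a subharmonic polynomial of degree $k$ with $P\ge\tQ+\beta|z|^k+1$. Then $\overline\Omega_P\subset\Sigma_0$, and
\[
K_P=\Phi(\overline\Omega_P)\cup\{0\}
\]
is compact and polynomially convex.
\end{thm}

We use Rossi's local maximum principle \cite{Rossi}. It says that if $q\in\widehat K\setminus K$, where $\widehat K$ is the polynomial hull of a compact set $K$, and if $B$ is a closed ball about $q$ missing $K$, then $q$ lies in the polynomial hull of $\widehat K\cap\partial B$. In a ball, polynomial and plurisubharmonic hulls agree \cite[Theorem 4.3.4]{Hormander}. So a function plurisubharmonic near $q$ cannot have a strict local maximum on $\widehat K$ at $q$.

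\begin{proof}[Proof of Theorem \ref{thm:hull}]
The inclusion follows from Theorem \ref{thm:chart}(4). The set $K=K_P$ is compact because $\Phi(x)\to0$ as $x\to\infty$.

Write points of the target as $(y_1,y',\xi)$. On $K$ we have $|\arg\xi|\le\alpha_0$ or $\xi=0$, and also $|y_1|\le|\xi|$ and $\|y'\|\le M|\xi|$. These conditions persist on $\widehat K$. The first one is convex. For the others, apply the definition of the hull to $(y_1,y')/(\xi+s)$, which is holomorphic on the half-space $\re\xi>-s$, and let $s\downarrow0$. Thus $t=(y_1,y')/\xi$ and $L=-\log\xi$ are holomorphic near $\widehat K\setminus\{0\}$, and $|\tau|\le1$, $\|t'\|\le M$ on that set.

We claim the following.
\begin{itemize}
\item[$(*)$] If $v$ is plurisubharmonic near $\widehat K\setminus\{0\}$, $v\le C(1+|\re L|)$ on $\widehat K\setminus\{0\}$, and $v\le0$ on $K\setminus\{0\}$, then $v\le0$ on $\widehat K\setminus\{0\}$.
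\end{itemize}
If not, then $v-s\re(1/\xi)$ is positive somewhere on $\widehat K\setminus\{0\}$ for small $s>0$, and it tends to $-\infty$ at $0$. For small $s'>0$, the function $v_1=v-s\re(1/\xi)+s'\|\cdot\|^2$ therefore attains its maximum on $\widehat K\setminus\{0\}$ at a point $q\notin K$. Then $v_1-s'\|\cdot-q\|^2$ is plurisubharmonic and has a strict maximum at $q$. This is impossible, and $(*)$ is proved.

Apply $(*)$ first to $\max(a(\tau)-\im L,\ \im L-b(\tau))$. It gives $\widehat K\setminus\{0\}\subset\Phi(\Sigma_0)$. So we may use $x=(z,\zeta,w)=\Phi^{-1}$ as coordinates near this set, and $\trho\le0$ on it. If $n>2$, apply $(*)$ next to $\log\|\zeta\|^2-\log(1-\trho)$. In all cases we obtain
\begin{equation}\label{eq:hull}
\re w+\|\zeta\|^2+\tQ(z)\le1\quad\text{on }\widehat K\setminus\{0\}.
\end{equation}

Now fix $\theta\in(0,1)$ and a smooth function $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $T\ge1$ put
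\[
m=\theta+(1-\theta)\chi(T^{-1}\log|z|),\qquad\psi=(1-m)P+m\tQ .
\]
On $\{|z|\le e^T\}$ we have $m=\theta$. For $|z|\ge1$, the terms of $\Delta\psi$ that contain derivatives of $m$ are $O(|z|^{k-2}/T)$, so $\Delta\psi\ge(\theta\beta-C/T)|z|^{k-2}$. Hence $\psi$ is subharmonic for large $T$. Also $\psi\le P$, and $\psi=\tQ$ for large $|z|$. So $\rho_\psi\le0$ on $K\setminus\{0\}$, and by \eqref{eq:hull} it is bounded above on $\widehat K\setminus\{0\}$. By $(*)$, $\rho_\psi\le0$ there. Letting $T\to\infty$ and then $\theta\to0$, we get $\rho_P\le0$ on $\widehat K\setminus\{0\}$. Thus $\widehat K=K$.
\end{proof}

\section{Boundary behavior of squeezing functions}\label{sec:bound}

In this section we prove the main result. Type always means D'Angelo type: the supremum, over germs of nonconstant holomorphic curves through the point, of the order of vanishing of a defining function along the curve divided by the multiplicity of the curve.

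\begin{thm}\label{thm:main}
For $n,k\ge2$ there is $c(n,k)>0$ with the following property. Let $D\subset\CC^n$ be a bounded pseudoconvex domain whose closure is a Stein compact. Suppose that $D$ has a $C^\infty$ defining function near $p\in\partial D$, that $p$ has type $k$, and that the Levi form at $p$ has rank at least $n-2$. Then
\[
\liminf_{D\ni x\to p}s_D(x)\ge c(n,k).
\]
\end{thm}

For the induction we must let the domain vary.

\begin{defn}
Let $D_\nu\subset\CC^n$ be bounded pseudoconvex domains and $p_\nu\in D_\nu$. Let $K$ be a Stein compact and $p\in K$. The sequence $(D_\nu,p_\nu)$ is \emph{admissible}, with limit $(K,p)$, if the following hold.
\begin{enumerate}
\item $p_\nu\to p$, and every neighborhood of $K$ contains $D_\nu$ for large $\nu$.
\item On a neighborhood $V$ of $p$ there are smooth functions $\rho_\nu\to\rho$, converging in $C^\infty_{\rm loc}$, with $d\rho\ne0$, $D_\nu\cap V=\{\rho_\nu<0\}$ and $K\cap V=\{\rho\le0\}$.
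\item Either $\rho(p)<0$, or $\rho(p)=0$ and $\{\rho=0\}$ has finite type $k$ and Levi rank at least $n-2$ at $p$.
\end{enumerate}
The \emph{type} of the sequence is $0$ in the first case of (3) and $k$ in the second.
\end{defn}

Call a polynomial in $z,\bar z$ \emph{mixed} if it is divisible by $z\bar z$. Denote by $P_d$ the homogeneous part of degree $d$ of a polynomial $P$, and by $\|P_d\|$ its maximum modulus on the unit circle. We need two standard facts.

(a) \emph{Let $P$ and the $\CC^{n-2}$-valued polynomial $R$ be mixed. If the domain $\{\rho_P+\re(R(z)\cdot\zeta)<0\}$ is Levi pseudoconvex, then $R=0$ and $P$ is subharmonic.} Indeed, the Levi condition gives $\Delta P+\re(\Delta R\cdot\zeta)\ge0$ for all $z,\zeta$. So $\Delta R=0$, and a harmonic mixed polynomial vanishes.

(b) \emph{Give $z,\zeta,w$ and their conjugates the weights $1,l/2,l$. Suppose that the Taylor series of $\rho$ at $0$ is $\rho_Q$ plus terms of weight $>l$, where $Q$ is homogeneous of degree $l$, subharmonic and not harmonic. Then $0$ has type $l$.} Indeed, $\rho$ vanishes to order $l$ along the $z$-axis. For any curve $x(s)$ through $0$, the number $\mu=\min(\operatorname{ord}z,\frac2l\operatorname{ord}\zeta,\frac1l\operatorname{ord}w)$ is at most its multiplicity, and
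\[
\rho(x(s))=\re(w_0s^{l\mu})+\|\zeta_0\|^2|s|^{l\mu}+Q(z_0s^\mu)+o(|s|^{l\mu}).
\]
Here $z_0,\zeta_0,w_0$ are the coefficients of $s^\mu,s^{l\mu/2},s^{l\mu}$ in the three components, and they are not all zero. Since $Q$ has positive mean on circles about $0$, the leading part does not vanish identically. So the order of vanishing is $l\mu$.

Our first lemma is the usual normal form (compare \cite{Catlin2,Cho}).

\begin{lem}\label{lem:normal}
Let $(D_\nu,p_\nu)$ be admissible of type $k\ge2$. After passing to a subsequence and applying automorphisms of $\CC^n$ that converge to an automorphism, we may assume that $p=0$, that $p_\nu=-\delta_\nu\e$ with $\delta_\nu>0$, and that at $0$
\begin{equation}\label{eq:normal}
\rho_\nu=\re w+\|\zeta\|^2+P_\nu(z)+\re(R_\nu(z)\cdot\zeta)+\text{terms of weight}>k,
\end{equation}
for the weights $1,k/2,k$. Here $P_\nu$ and $R_\nu$ are mixed, of degrees at most $k$ and $k/2$. Moreover $R_\nu\to0$ and $P_\nu\to Q'$, where $Q'$ is homogeneous of degree $k$, subharmonic, and $\|Q'\|=1$.
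\end{lem}
\begin{proof}
Move a point of $\{\rho_\nu=0\}$ nearest to $p_\nu$ to the origin. After a unitary and a positive diagonal change of coordinates, $p_\nu$ lies on the negative real $w$-axis, the linear part of $\rho_\nu$ is $\re w$, and its Hermitian quadratic part in $\zeta$ is $\|\zeta\|^2$. By the rank assumption, these affine maps converge to an invertible one along a subsequence.

For $d=2,\dots,k$ in turn, make two substitutions. The first, $\zeta\mapsto\zeta+z^{d-1}v$ with a suitable $v\in\CC^{n-2}$, removes the terms $z^{d-1}\bar\zeta_j$ and their conjugates. The second, $w\mapsto w+h(z,\zeta)$ with $h$ holomorphic and homogeneous of degree $d$, removes the pluriharmonic terms of degree $d$ from $\rho_\nu(z,\zeta,0)$. Neither changes the terms of lower degree of $\rho_\nu(z,\zeta,0)$, and both fix the $w$-axis pointwise. Their coefficients converge as $\nu\to\infty$. This gives \eqref{eq:normal}.

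Let $P_\infty,R_\infty$ be the limits, and $l=\min(\operatorname{ord}P_\infty,2\operatorname{ord}R_\infty)$. Since $\rho$ vanishes to order at most $k$ along the $z$-axis, we have $l\le k$. As $r\to0$, the functions $r^{-l}\rho(rz,r^{l/2}\zeta,r^lw)$ converge in $C^\infty_{\rm loc}$ to the part of $\rho$ of weight $l$. So this part defines a Levi pseudoconvex domain. By (a), $2\operatorname{ord}R_\infty>l$, and the part of degree $l$ of $P_\infty$ is nonzero and subharmonic. By (b), $l=k$. Finally rescale $z$ to get $\|Q'\|=1$.
\end{proof}

Now fix a homogeneous subharmonic mixed polynomial $Q\ne0$ of degree $k$, and the objects attached to it in \S\ref{sec:chart}. Call $(P,\delta)$ a \emph{normalized pair} for $Q$ if $P$ is a subharmonic mixed polynomial of degree at most $k$, $\delta\ge0$, and
\[
\|P_k-Q\|\le\beta,\qquad\max(\delta,\|P_2\|,\dots,\|P_{k-1}\|)=1.
\]
These pairs form a compact set. By Theorem \ref{thm:chart}(4) and homogeneity, we can choose $0<\theta\le\min(\beta,1/2)$ such that
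\begin{equation}\label{eq:cone}
\{x:\ \trho+\beta|z|^k+\|\zeta\|^2<\theta[x]^k\}\subset\Int\Sigma_1 .
\end{equation}
Choose $C_0$ such that
\begin{equation}\label{eq:young}
2\sum_{d=0}^{k-1}s^d\le\frac\theta2s^k+C_0\qquad(s\ge0),
\end{equation}
and put $A=2C_0+1$. For a normalized pair we have $P_k\ge\tQ+2\beta|z|^k$, and so $P+A\ge\tQ+\beta|z|^k+1$. Set
\[
K(P)=K_{P+A},\qquad p(\delta)=\Phi(-(A+\delta)\e),\qquad\rho^P=\rho_{P+A}\circ\Phi^{-1}.
\]
Fix an open set $V_0\Subset\Phi(\Int\Sigma_1)$ containing $p(\delta)$ for all $\delta\in[0,1]$. These objects have two properties.

(c) \emph{$K(P)$ is a Stein compact and $K(P)\cap V_0=\{\rho^P\le0\}\cap V_0$. Either $\rho^P(p(\delta))<0$, or $p(\delta)$ is a point of $\{\rho^P=0\}$ of type less than $k$ and Levi rank at least $n-2$.} The first assertion follows from Theorem \ref{thm:hull}. For the second, note that $\rho^P(p(\delta))=-\delta$. If $\delta=0$, then the lowest nonzero part of $P$ has degree less than $k$. It is mixed and subharmonic, so (b) applies.

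(d) \emph{If normalized pairs $(P^j,\delta^j)$ converge to $(P,\delta)$, then $\rho^{P^j}\to\rho^P$, $p(\delta^j)\to p(\delta)$, and every neighborhood of $K(P)$ contains $K(P^j)$ for large $j$.} Indeed, any sequence $x_j\in\overline\Omega_{P^j+A}$ has a subsequence which converges to a point of $\overline\Omega_{P+A}$ or tends to infinity. In the latter case $\Phi(x_j)\to0$.

The second lemma lowers the type.

\begin{lem}\label{lem:reduce}
Let $(D_\nu,p_\nu)$ be as in the conclusion of Lemma \ref{lem:normal}, with $\|Q'-Q\|\le\beta$. After passing to a subsequence, there are a normalized pair $(P,\delta)$ for $Q$ and pointed domains $(D_\nu',p_\nu')$, biholomorphic to $(D_\nu,p_\nu)$, which form an admissible sequence with limit $(K(P),p(\delta))$, with $V=V_0$ and $\rho=\rho^P$. The type of this sequence is less than $k$.
\end{lem}
\begin{proof}
Let $r_\nu>0$ be the least number $r$ such that
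\[
\delta_\nu\le r^k,\qquad\|P_{\nu,d}\|\le r^{k-d}\ \ (d<k),\qquad\|R_{\nu,d}\|\le r^{k/2-d}\ \ (d<k/2).
\]
Then $r_\nu\to0$. Along a subsequence $\delta_\nu/r_\nu^k\to\delta$, and by Taylor's formula
\[
r_\nu^{-k}\rho_\nu(r_\nu\star x)\to\rho_P+\re(R(z)\cdot\zeta)\quad\text{in }C^\infty_{\rm loc}(\CC^n),
\]
where $P,R$ are mixed and $P_k=Q'$. By (a), $R=0$ and $P$ is subharmonic. For each $\nu$ one of the inequalities defining $r_\nu$ is an equality. Since $R=0$, for large $\nu$ it is not one of the last group. Hence $(P,\delta)$ is normalized.

By \eqref{eq:young}, the terms of weight less than $k$ in \eqref{eq:normal} have total modulus at most
\[
2\sum_{d=0}^{k-1}r_\nu^{k-d}[x]^d\le\frac\theta2[x]^k+C_0r_\nu^k .
\]
The rest of $\rho_\nu-\rho_{Q'}$ has modulus at most $\frac\theta2[x]^k$ on a fixed small ball $B$ about $0$, for large $\nu$. Thus
\[
\trho+\beta|z|^k+\|\zeta\|^2\le\rho_{Q'}<\theta[x]^k+C_0r_\nu^k\quad\text{on }D_\nu\cap B .
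\]
Replacing $x$ by $x-Ar_\nu^k\e$ lowers the left side by $Ar_\nu^k$, and changes $[x]^k$ by at most $Ar_\nu^k$. Since $(1-\theta)A\ge C_0$, \eqref{eq:cone} shows that
\begin{equation}\label{eq:shift}
(D_\nu\cap B)-Ar_\nu^k\e\subset\Int\Sigma_1 .
\end{equation}
Since $\rho=\rho_{Q'}+O([x]^{k+1})$, \eqref{eq:cone} also shows that $K\setminus\{0\}$ lies in $\Int\Sigma_1$ near $0$.

Let $U$ and $G$ be given by Theorem \ref{thm:infinity}. For large $\nu$ we have $D_\nu-Ar_\nu^k\e\subset U$. In a small ball about $0$ this follows from \eqref{eq:shift}. Outside that ball, the sets $D_\nu$ accumulate only on a compact subset of $K\setminus\{0\}\subset U$. Put
\[
\tilde D_\nu=r_\nu^{-1}\star D_\nu-A\e,\qquad G_\nu(x)=r_\nu G(r_\nu\star x).
\]
The map $G_\nu$ is injective on $r_\nu^{-1}\star U$. For large $\nu$ this set contains $\tilde D_\nu$ and any given compact subset of $\Int\Sigma_1$. By Theorem \ref{thm:infinity}, $\|G_\nu(x)\|\le C/[x]$, and $G_\nu\to\Phi$ locally uniformly on $\Int\Sigma_1$. Define
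\[
D_\nu'=G_\nu(\tilde D_\nu),\qquad p_\nu'=G_\nu\bigl(-(A+\delta_\nu/r_\nu^k)\e\bigr).
\]
Then $(D_\nu',p_\nu')$ is biholomorphic to $(D_\nu,p_\nu)$, and $p_\nu'\to p(\delta)$.

Let $x_\nu\in\tilde D_\nu$. Along a subsequence tending to infinity, $G_\nu(x_\nu)\to0$. Along a subsequence converging to $x$, we have $x\in\overline\Omega_{P+A}\subset\Int\Sigma_1$ and $G_\nu(x_\nu)\to\Phi(x)$. So every neighborhood of $K(P)$ contains $D_\nu'$ for large $\nu$. In particular these domains are bounded.

For large $\nu$ the inverse $G_\nu^{-1}$ is defined on $V_0$, and it converges there to $\Phi^{-1}$. Because $G_\nu$ is injective on its whole domain, $D_\nu'\cap V_0$ is the set where $r_\nu^{-k}\rho_\nu(r_\nu\star(G_\nu^{-1}+A\e))$ is negative. These functions converge to $\rho^P$ in $C^\infty_{\rm loc}(V_0)$. Together with (c), this proves the lemma.
\end{proof}

\begin{prop}\label{prop:positive}
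Every admissible sequence satisfies $\liminf s_{D_\nu}(p_\nu)>0$.
\end{prop}
\begin{proof}
If the type is $0$, there are fixed $r,R>0$ with $B(p_\nu,r)\subset D_\nu\subset B(p_\nu,R)$ for large $\nu$. Then $s_{D_\nu}(p_\nu)\ge r/R$.

Suppose the proposition fails, and take an admissible sequence of least type $k\ge2$ with $s_{D_\nu}(p_\nu)\to0$. Apply Lemma \ref{lem:normal}, and then Lemma \ref{lem:reduce} with $Q=Q'$. Since the squeezing function is a biholomorphic invariant, we get such a sequence of smaller type. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $p_\nu\in D$ tends to $p$, then $(D,p_\nu)$ is admissible of type $k$, with $K=\overline D$. So it suffices to show that the lower limit in Proposition \ref{prop:positive} is bounded away from zero over all admissible sequences of a given type $k\ge2$.

Suppose not. Then for each $j$ there is an admissible sequence $(D^j_\nu,p^j_\nu)_\nu$ of type $k$ with $s_{D^j_\nu}(p^j_\nu)<1/j$ for all $\nu$. Put it in the form of Lemma \ref{lem:normal}, with limit polynomial $Q^j$. We may assume that $Q^j\to Q$. Then $Q$ is homogeneous of degree $k$, mixed and subharmonic, and $\|Q\|=1$.

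For large $j$, Lemma \ref{lem:reduce} applies to the $j$th sequence with this one polynomial $Q$, and hence with the same $\Phi$, $A$ and $V_0$. So we may replace the $j$th sequence by one with limit $(K(P^j),p(\delta^j))$, whose defining functions converge to $\rho^{P^j}$ on $V_0$. We may also assume that the normalized pairs $(P^j,\delta^j)$ converge to $(P,\delta)$. By (c) and (d), if $\nu(j)$ grows fast enough, the diagonal sequence $(D^j_{\nu(j)},p^j_{\nu(j)})$ is admissible with limit $(K(P),p(\delta))$. The squeezing functions tend to $0$ along it, which contradicts Proposition \ref{prop:positive}.
\end{proof}

\begin{cor}\label{cor:hhr}
Let $D\subset\CC^n$ be a bounded pseudoconvex domain with $C^\infty$ boundary of finite type, whose Levi form has rank at least $n-2$ everywhere. Then $D$ is holomorphic homogeneous regular. In particular, this holds for every bounded pseudoconvex domain in $\CC^2$ with $C^\infty$ boundary of finite type.
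\end{cor}
\begin{proof}
A smoothly bounded pseudoconvex domain of finite type has Catlin's property (P) \cite{Catlin1}, and so its closure is a Stein compact \cite{Sibony}; see also \cite[Chapter 4]{Straube}. Thus Theorem \ref{thm:main} applies at every boundary point. On $D$ itself, $s_D$ is positive and continuous \cite[Theorem 3.1]{DGZ1}. Since $\overline D$ is compact, $s_D$ cannot tend to $0$ along any sequence.
\end{proof}

\section{Squeezing functions on some special domains}\label{sec:special}

In this last section we consider the unbounded models, and then the limits of the hypotheses. The squeezing function of a domain biholomorphic to a bounded one is defined by invariance.

\begin{thm}\label{thm:models}
Let $P$ be a real polynomial on $\CC$ such that $\Delta P$ is nonnegative, not identically zero, and of degree $k-2$. Then $\Omega_P\subset\CC^n$ is biholomorphic to a bounded domain with polynomially convex closure. Moreover $s_{\Omega_P}\ge c'(n,k)$ everywhere, where $c'(n,k)>0$ does not depend on $P$.
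\end{thm}
\begin{proof}
Let $x\in\Omega_P$. Translate $(z,\zeta)$ and add a holomorphic polynomial in $(z,\zeta)$ to $w$, so that $P$ becomes mixed of degree $k$ and $x=-\delta\e$ with $\delta>0$. Rescale $z$ so that $\|P_k\|=1$. The substitution $x\mapsto r\star x$ multiplies $P_d$ by $r^{d-k}$ and $\delta$ by $r^{-k}$. So we can arrange that $(P,\delta)$ is a normalized pair for $Q=P_k$. Now $\Omega_P$ is a translate of $\Omega_{P+A}$. By Theorem \ref{thm:hull}, $\Phi(\Omega_{P+A})$ is bounded and its closure $K(P)$ is polynomially convex.

If there were no constant $c'(n,k)$, we would get such pairs $(P^j,\delta^j)$ with $s_{\Omega_{P^j}}(-\delta^j\e)\to0$. We may assume that they converge to $(P,\delta)$. For large $j$ they are all normalized for $Q=P_k$. By (c) and (d), the sequence $(\Phi(\Omega_{P^j+A}),p(\delta^j))$ is admissible. This contradicts Proposition \ref{prop:positive}.
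\end{proof}

In \cite{AGK}, a \emph{Kohn--Nirenberg domain} is a domain $\{\re w+P(z)<0\}\subset\CC^2$, where $P$ is a homogeneous polynomial of even degree at least $4$ with $\Delta P>0$ off the origin. Theorem \ref{thm:models} answers the question stated in the introduction of that paper.

\begin{cor}
Every Kohn--Nirenberg domain, for instance
\[
\Bigl\{\re w+|z|^8+\frac{15}7|z|^2\re z^6<0\Bigr\},
\]
is biholomorphic to a bounded holomorphic homogeneous regular domain.
\end{cor}

\begin{rem}
A bounded domain with real analytic boundary has finite type \cite{DF}. So by Corollary \ref{cor:hhr}, all bounded pseudoconvex domains in $\CC^2$ with real analytic boundary are holomorphic homogeneous regular.
\end{rem}

\begin{rem}
The rank $n-2$ cannot be replaced by $n-3$ in Theorem \ref{thm:main} or Corollary \ref{cor:hhr}. By \cite[Theorem 1]{FR}, the squeezing function of a bounded domain in $\CC^3$ has no positive lower bound near a smooth pseudoconvex point of Bloom--Graham type $d$, if two smooth complex curves with different tangents have order of contact greater than $2d$ there. This applies, with $d=4$, to the finite type domain
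\[
\{|w|^2+|z_1z_2|^2+|z_1|^{10}+|z_2|^{10}<1\}
\]
at the point $(0,0,1)$.
\end{rem}

\begin{rem}
Our constants come from compactness and are not explicit. For convex domains there is a lower bound that depends only on the dimension \cite{NA}. We do not know whether $c(n,k)$ can be chosen independent of $k$.
\end{rem}

\end{document}
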